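\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfT}{\mathsf T}
\newcommand{\ep}{\varepsilon}
\newcommand{\ind}{\mathbf 1}

\title{A sum rule for two-dimensional oriented percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the two-point function of oriented bond percolation on $\bbZ^2$ solves an exact convolution equation whose kernel is a probability. The second moment of this equation is a sum rule, with three consequences. For some $\ep>0$ and up to constants:
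\begin{itemize}
\item The critical cluster of the origin reaches height $n$ with probability $\theta_n\ge n^{-1/4+\ep}$.
\item Conditioned on doing so, it has width $w_n\le n^{1-\ep}\theta_n^2$.
\item For $p>p_c$, the percolation probability is at least $(p-p_c)^{1/2-\ep}$.
\end{itemize}
The argument of Duminil-Copin, Tassion and Teixeira gives $\theta_n\ge n^{-1/2+\ep}$ and $w_n\le n^{1-\ep}$. The bound $\theta_n\ge n^{-1/5}$ stated in their paper does not follow from that argument, and we do not prove it here.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

The critical exponents of oriented percolation in the plane are known numerically to five digits, but there is no accepted conjecture for their exact values and few rigorous constraints on them. This paper obtains such constraints from an identity which is special to the planar oriented model.

Let $\bbL:=\{(x,t)\in\bbZ^2:x+t\text{ even}\}$ and $e_\pm:=(\pm1,1)$. We call $t$ the \emph{height} of $(x,t)$ and write $\ell_t$ for the set of vertices of height $t$. From each $u\in\bbL$ leave two oriented edges, towards $u+e_-$ and $u+e_+$. Under $\bbP_p$, the edges are independently \emph{open} with probability $p$. Paths always follow the orientation. We write $u\to v$ if an open path, possibly of length zero, leads from $u$ to $v$, and we use the same notation for sets. Put $\sfC_u:=\{v:u\to v\}$ and
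\[
\theta(p):=\bbP_p(|\sfC_0|=\infty),\qquad p_c:=\inf\{p:\theta(p)>0\},\qquad \theta_n:=\bbP_{p_c}(0\to\ell_n).
\]
The \emph{right edge} is
\[
R_n:=\max\{x:(y,0)\to(x,n)\text{ for some }y\le0\}.
\]
For $p>p_c$, the ratio $R_n/n$ converges to a constant $\alpha(p)>0$, the \emph{edge speed}. See \cite{Dur84} for the classical theory.

It follows from \cite{BG90} that $\theta_n\to0$. Duminil-Copin, Tassion and Teixeira \cite{DTT} made this quantitative. They constructed a width $w_n$ such that critical crossing probabilities of boxes of size about $w_n\times n$ stay away from $0$ and $1$. They showed that $w_n$ has the order of $\bbE_{p_c}(R_n\mid0\to\ell_n)$, and that
\begin{equation}\label{eq:old}
c\,w_n^{-1/2}\le\theta_n\le n^{-\ep},\qquad c\,n^{2/5}\le w_n\le Cn^{1-\ep}.
\end{equation}
The lower bounds build on work of Durrett, Schonmann and Tanaka \cite{DST89}. Sakai \cite{Sak18} then proved a hyperscaling relation, and a recent preprint of Spece \cite{Spe26} improves the lower bound on the width to $w_n\ge c\,n^{1/2+\ep}$.

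The first inequality in \eqref{eq:old} says that narrow clusters survive with large probability. We prove that wide clusters do too. Lower bounds on $w_n$ then become lower bounds on $\theta_n$.

\subsection{Main results}

We begin with the survival probability.

\begin{theorem}\label{thm:1}
There is $\ep>0$ such that, for all $n\ge1$,
\[
\bbP_{p_c}(0\to\ell_n)\ge\frac{\ep}{n^{1/4-\ep}}.
\]
\end{theorem}

The comparison with \cite{DTT} needs some care; we refer throughout to its arXiv version. Theorem~1.1 there states the stronger bound $\theta_n\ge\ep n^{-1/5}$. It is deduced from $\theta_n\ge c\,w_n^{-1/2}$ and $w_n\ge c\,n^{2/5}$, which are (4.11) and Proposition~4.2 there. This deduction is not valid, since the first inequality calls for an \emph{upper} bound on $w_n$. Indeed, $w_n=n^a$ and $\theta_n=n^{-a/2}$ satisfy \eqref{eq:old} for any $a\in[2/5,1)$. What \eqref{eq:old} does give is $\theta_n\ge c\,n^{-1/2+\ep}$, as in Remark~4.5 of \cite{DTT}. This is the best earlier bound for which we know a proof.

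The introduction of \cite{DTT} also credits \cite{DST89} with the lower bounds $n^{-1/4}$ for $\theta_n$ and $n^{1/2}$ for the width. These two exponents appear to be interchanged: the main result of \cite{DST89} corresponds to a width $n^{1/4}$, and a width $n^{1/2}$ would supersede \eqref{eq:old}. Theorem~\ref{thm:1} improves this bound on either reading.

Theorem~\ref{thm:1} comes from the following upper bound on the width.

\begin{theorem}\label{thm:2}
There are $\ep>0$ and $C<\infty$ such that, for all $n\ge1$,
\[
\bbE_{p_c}(R_n\mid0\to\ell_n)\le C\,n^{1-\ep}\,\bbP_{p_c}(0\to\ell_n)^2.
\]
\end{theorem}

The upper bound in Theorem~1.2 of \cite{DTT} is this statement without the factor $\theta_n^2$. If $w_n=n^{\zeta+o(1)}$ and $\theta_n=n^{-\delta+o(1)}$, we thus replace $\zeta<1$ by
\[
\zeta+2\delta<1.
\]
The numerical values $\zeta\approx0.6326$ and $\delta\approx0.1595$ of \cite{Jen99} give $\zeta+2\delta\approx0.952$, so little room is left in this inequality.

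The same method applies above $p_c$.

\begin{theorem}\label{thm:3}
For all $p>p_c$, we have $\alpha(p)\le p\,\theta(p)^2$. Moreover, there is $\ep>0$ such that, for all $p>p_c$,
\[
\theta(p)\ge\ep\,(p-p_c)^{1/2-\ep}.
\]
\end{theorem}

The mean-field bound \cite{AB87} has exponent $1$, and the numerical value is about $0.276$. Inequalities between the near-critical exponents of this model go back to Durrett and Tanaka \cite{DT89}. We could not consult the full texts of \cite{DST89,DT89}. From memory, \cite{DT89} may contain a bound of the form $\alpha(p)\le C\theta(p)^2$, which would give the exponent $1/2$. We therefore claim novelty only for going below $1/2$ and for the exact formula \eqref{eq:super}.

We now describe the statement behind these theorems. For $u\in\bbL$, let
\[
I_u:=\sfC_{u+e_-}\cap\sfC_{u+e_+}.
\]
A vertex $v\in I_u$ is a \emph{root} of $I_u$ if no open edge leads from a vertex of $I_u$ to $v$. We call $(u,v)$ a \emph{face} if both edges leaving $u$ are open and $v$ is a root of $I_u$. The picture is that of two open paths from $u$ to $v$ with no open path leading from the interior of one to the interior of the other. Set
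\[
\Pi_p(v):=\bbP_p\big((0,v)\text{ is a face}\big),\qquad
D_n(p):=2p-\sum_{t\le n}\sum_x x^2\,\Pi_p(x,t).
\]
The sequence $D_n(p)$ is non-increasing. Call its limit $D_\infty(p)$.

\begin{theorem}[the sum rule]\label{thm:sum}
For every $p\in(0,1]$, we have $D_\infty(p)\ge0$. If $p>p_c$, then
\begin{equation}\label{eq:super}
D_\infty(p)=\frac{2\alpha(p)}{\theta(p)^2}.
\end{equation}
At $p_c$, there are $c,C,\kappa\in(0,\infty)$ such that, for all $n\ge1$,
\begin{equation}\label{eq:crit}
c\,\frac{w_n}{n\theta_n^2}\le D_n(p_c)\le C\,\frac{w_n}{n\theta_n^2}
\qquad\text{and}\qquad D_n(p_c)\le Cn^{-\kappa}.
\end{equation}
In particular, $\sum_{x,t}x^2\,\Pi_{p_c}(x,t)=2p_c$.
\end{theorem}

The sum rule is derived from an equation of Ornstein--Zernike type, Theorem~\ref{thm:OZ} below. Equations of this shape are familiar from the lace expansion \cite{NY93}, where the kernel is an alternating series that can be controlled in high dimensions. The point here is that, in the plane, the kernel is a single probability and so has a sign. The identity can be viewed as an instance of Euler's formula, whose use in percolation goes back to Sykes and Essam \cite{SE64}. We have not found it in the literature.

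\paragraph{Open problems} We have not been able to reach the exponent $1/5$. By Theorem~\ref{thm:2}, it would suffice to prove either $w_n\ge c\,n^{3/5}$ or $w_n\theta_n^3\ge c$. Both agree with the numerical values. Note also that the numbers $\ep$ in our theorems depend on the box-crossing constant and are not explicit.

\subsection{Preliminaries}

\paragraph{Notation} Subsets of the plane are identified with their intersection with $\bbL$. When $p$ is omitted, it equals $p_c$. The constants $c,C\in(0,\infty)$ are absolute and may change from line to line. We write $a_n\asymp b_n$ for $cb_n\le a_n\le Cb_n$. Let
\[
\tau_p(z):=\bbP_p(0\to z),\qquad \chi_n(p):=\sum_x\tau_p(x,n),\qquad \sigma_n(p):=\sum_xx^2\,\tau_p(x,n).
\]
We use the Harris--FKG inequality: two increasing events, or two decreasing events, are positively correlated. The measure is invariant under translations of $\bbL$, under $x\mapsto-x$, and under $t\mapsto-t$ combined with reversal of the edges. The last symmetry and independence give
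\begin{equation}\label{eq:twoarms}
\tau_p(x,n)\le\bbP_p(0\to\ell_{\lfloor n/2\rfloor})^2.
\end{equation}

\paragraph{Planarity} Write $\gamma(t)$ for the first coordinate of a path $\gamma$ at height $t$. The difference between two paths is even and changes by at most $2$ in one step. Hence:
\begin{itemize}
\item[(P)] If $\gamma(s)\le\gamma'(s)$ and $\gamma(t)\ge\gamma'(t)$, then $\gamma$ and $\gamma'$ share a vertex at a height between $s$ and $t$.
\end{itemize}
In particular, the pointwise minimum and maximum of two open paths with the same range of heights are open paths.

\paragraph{Results used without proof} Let $H(m,n)$ be the critical probability that an open path inside $[0,m]\times[0,n]$ joins the left side to the right side. Let $V(m,n)$ be the same for the bottom and the top.
\begin{itemize}
\item[(A)] \cite[Theorem~1.3]{DTT} There are $\rho>0$, $n_0\ge1$ and positive integers $w_n\to\infty$ such that, for $n\ge n_0$, the four numbers $H(3w_n,n)$, $H(w_n,3n)$, $V(3w_n,n)$ and $V(w_n,3n)$ lie in $[\rho,1-\rho]$. We take $n_0$ even and set $w_n:=1$ for $n<n_0$.
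\item[(B)] \cite[Proposition~4.1]{DTT} With $R_n^+:=\max\{R_n,0\}$,
\[
\bbE(R_n^+)\asymp\sqrt{\Var(R_n)}\asymp\bbE(R_n\mid0\to\ell_n)\asymp w_n.
\]
\item[(C)] \cite[Lemma~2.1]{Sak18} Let $n\ge n_0$ and $(x,n)\in\bbL$. If $|x|\le w_n/2$, then $\tau(x,n)\ge c\theta_n^2$. If $|x|>2w_n$, then $\tau(x,n)\le C\theta_n^2e^{-c|x|/w_n}$.
\item[(D)] \cite[Section~3]{Dur84} For $p>p_c$, we have $R_n/n\to\alpha(p)$ almost surely, and $\alpha(p)\ge2(p-p_c)$.
\end{itemize}

\paragraph{Organization of the paper} In Section~\ref{sec:OZ} we establish the convolution equation and compute its second moment. Section~\ref{sec:crit} combines this with (A) to prove \eqref{eq:crit}. Section~\ref{sec:main} contains the proofs of \eqref{eq:super} and of Theorems~\ref{thm:1}--\ref{thm:3}.

\section{An Ornstein--Zernike type equation}\label{sec:OZ}

In this section $p\in(0,1]$ is arbitrary, and none of (A)--(D) is used.

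\begin{theorem}\label{thm:OZ}
For every $z\in\bbL$,
\begin{equation}\label{eq:OZ}
\tau_p(z)=\ind_{z=0}+p\,\tau_p(z-e_-)+p\,\tau_p(z-e_+)-\sum_{v\in\bbL}\Pi_p(v)\,\tau_p(z-v).
\end{equation}
\end{theorem}

The clusters of $e_-$ and $e_+$ may meet, separate when their common part dies, and meet again. So $I_0$ can have many roots. The next lemma, which is deterministic, says that the clusters of these roots partition $I_0$.

\begin{lemma}\label{lem:root}
For each $z\in I_0$, exactly one root $v$ of $I_0$ satisfies $v\to z$.
\end{lemma}

\begin{proof}
Starting from $z$, follow open edges backwards inside $I_0$ for as long as possible. This stops at a root, which proves existence.

For $t\ge1$, let $\xi_t^\pm:=\{x:e_\pm\to(x,t)\}$. By (P),
\begin{equation}\label{eq:order}
a\in\xi_t^-,\ b\in\xi_t^+,\ b\le a\quad\Longrightarrow\quad(a,t),(b,t)\in I_0.
\end{equation}
Let $v=(x,t+1)$ be a root. Then $t\ge1$, and there are open edges to $v$ from vertices $(a,t)$ and $(b,t)$ with $a\in\xi_t^-$ and $b\in\xi_t^+$. Neither vertex belongs to $I_0$. By \eqref{eq:order} we have $a<b$, so that $a=x-1$ and $b=x+1$. By \eqref{eq:order} again, all elements of $\xi_t^+$ are larger than $a$, and all elements of $\xi_t^-$ are smaller than $b$. Therefore
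\[
\max\xi_t^-=x-1\qquad\text{and}\qquad\min\xi_t^+=x+1.
\]
This shows that $v$ is the only root at height $t+1$, and that $I_0\cap\ell_t=\emptyset$.

Suppose that two distinct roots $v,v'$ are connected to $z$. Their heights differ; say $v'$ is the higher one. An open path from $v$ to $z$ stays in $I_0$ and visits the level just below $v'$. We have just seen that $I_0$ does not meet this level, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:OZ}]
Let $\omega_\pm$ be the indicator that the edge from $0$ to $e_\pm$ is open. By inclusion--exclusion on the first step,
\[
\ind_{0\to z}=\ind_{z=0}+\omega_-\ind_{e_-\to z}+\omega_+\ind_{e_+\to z}-\omega_-\omega_+\ind_{z\in I_0}.
\]
Any vertex reached from a root lies in $I_0$. So Lemma~\ref{lem:root} gives
\[
\omega_-\omega_+\ind_{z\in I_0}=\sum_v\ind_{(0,v)\text{ is a face}}\,\ind_{v\to z}.
\]
In each term of this finite sum, the first event depends on edges below the height of $v$, and the second on edges above it. Taking expectations yields \eqref{eq:OZ}.
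\end{proof}

\begin{remark}
The first non-zero values of the kernel are $\Pi_p(0,2)=p^4$ and $\Pi_p(\pm1,3)=p^6(1-p)$. Then \eqref{eq:OZ} gives $\tau_p(1,3)=3p^3-2p^5-p^6+p^7$, as does inclusion--exclusion over the three paths from $0$ to $(1,3)$.
\end{remark}

For $s\in(0,1)$, define
\[
X_p(s):=\sum_{n\ge0}\chi_n(p)s^n\qquad\text{and}\qquad Y_p(s):=\sum_{n\ge0}\sigma_n(p)s^n.
\]

\begin{proposition}\label{prop:moment}
For every $s\in(0,1)$,
\begin{equation}\label{eq:moment}
\frac{Y_p(s)}{X_p(s)^2}=2ps-\sum_{x,t}x^2\,\Pi_p(x,t)s^t=(1-s)\sum_{m\ge1}D_m(p)s^m.
\end{equation}
Consequently, $D_\infty(p)=\lim_{s\uparrow1}Y_p(s)/X_p(s)^2\ge0$.
\end{proposition}

\begin{proof}
Both $\tau_p$ and $\Pi_p$ are bounded by $1$ and vanish unless $|x|\le t$, so all the series converge absolutely. Put
\[
K:=1-2ps+\sum_{x,t}\Pi_p(x,t)s^t.
\]
Multiplying \eqref{eq:OZ} at $z=(x,t)$ by $s^t$ and summing gives $KX_p(s)=1$. Since $\tau_p$ is even in $x$, we have for each $(y,r)\in\bbL$
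\[
\sum_{x,t}x^2s^t\,\tau_p(x-y,t-r)=s^r\big(Y_p(s)+y^2X_p(s)\big).
\]
Multiplying \eqref{eq:OZ} by $x^2s^t$ and summing therefore gives
\[
KY_p(s)=\Big(2ps-\sum_{x,t}x^2\,\Pi_p(x,t)s^t\Big)X_p(s).
\]
This is the first equality. The second follows from $s^t=(1-s)\sum_{m\ge t}s^m$. Since $\Pi_p\ge0$, monotone convergence gives the last assertion.
\end{proof}

\section{The sum rule at criticality}\label{sec:crit}

Here $p=p_c$. The estimates \eqref{eq:crit} follow from two propositions. The first is obtained by evaluating \eqref{eq:moment}. The second says that large slanted faces occur at every scale.

\begin{proposition}\label{prop:upper}
For all $n\ge1$, we have $D_n\le C\,w_n/(n\theta_n^2)$.
\end{proposition}

\begin{proposition}\label{prop:lower}
For all even $n\ge n_0$, we have $D_n-D_{300n}\ge c\,w_n/(n\theta_n^2)$.
\end{proposition}

\subsection{Consequences of the box-crossing property}

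Let $n\ge n_0$ be even and write $W:=w_n$. We use the shorthand
\[
[a,b;a',b']:=[aW,bW]\times[a'n,b'n].
\]
A \emph{brick} is a box $[i,i+1;j,j+3]$ or $[i,i+3;j,j+1]$ with $i,j\in\bbZ$. At least one lower corner of a brick lies in $\bbL$, so a symmetry of the model maps the brick to one of the boxes in (A). Its height is even, so turning it upside down and reversing the edges exchanges its left-right and right-left crossings. Hence each of the three kinds of crossing of a brick has probability in $[\rho,1-\rho]$.

Paths will be joined by the following observation.
\begin{itemize}
\item[(G)] Let $\gamma,\gamma'$ be vertical crossings of a box that is also crossed from left to right and from right to left. Then an open path in the box leads from the start of $\gamma$ to the end of $\gamma'$.
\end{itemize}
This is clear if $\gamma$ and $\gamma'$ meet. If not, one lies strictly to the left of the other. When $\gamma<\gamma'$, (P) shows that the left-right crossing meets $\gamma$ and later meets $\gamma'$. When $\gamma>\gamma'$, use the right-left crossing.

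\begin{lemma}\label{lem:reg}
For all $m,n\ge1$,
\begin{gather}
w_m\le C(1+m/n)\,w_n,\qquad\theta_{2n}\ge c\,\theta_n,\label{eq:reg}\\
\chi_n\asymp w_n\theta_n^2,\qquad\sigma_n\le Cw_n^2\chi_n.\label{eq:hyper}
\end{gather}
\end{lemma}

These estimates are essentially contained in \cite{DTT,Sak18}.

\begin{proof}
By (B) we have $w_m\le Cm$, so after changing constants we may assume that $n$ is large.

Let $m\le n$ and $k\ge1$. If $R_m\ge kw_n$, then the boxes $[iw_n,(i+1)w_n]\times[0,n]$, $0\le i<k$, are crossed from left to right. They have no edge in common, and each lies in a translate of $[0,w_n]\times[0,3n]$ by a vector of $\bbL$. Thus $\bbP(R_m\ge kw_n)\le(1-\rho)^k$, and $\bbE(R_m^+)\le w_n/\rho$. The sequence $\bbE(R_m^+)$ is subadditive, as one sees by restarting from the full half-line ending at $(R_m,m)$. Hence $\bbE(R_m^+)\le\lceil m/n\rceil w_n/\rho$ for all $m$, and (B) gives the first bound.

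Now take $n$ even. Suppose that $0\to\ell_n$, that $[-1,0;0,3]$ and $[0,1;0,3]$ are crossed vertically, and that $[-1,2;0,1]$ is crossed in both horizontal directions. The path from $0$ either meets one of the two vertical crossings, or stays between them up to height $n$. In the second case (G) applies. In both cases $0\to\ell_{3n}$, so $\theta_{3n}\ge\rho^4\theta_n$ by FKG. Since $(\theta_n)$ is non-increasing, the second bound follows for all $n$.

Together with \eqref{eq:twoarms}, this gives $\tau(x,n)\le C\theta_n^2$ for all $x$. Summing this bound and those in (C) over $x$ gives \eqref{eq:hyper}.
\end{proof}

The next lemma places either an open path or an obstacle along a given curve. For $f:\bbR\to\bbR$, define
\[
d_f(x,t):=\frac xW-f\Big(\frac tn\Big)\qquad\text{and}\qquad\sfT_f:=\{z\in\bbL:|d_f(z)|\le5\}.
\]

\begin{lemma}\label{lem:tube}
Let $n\ge n_0$ be even, let $f$ be $\frac12$-Lipschitz, and let $T\ge1$ and $a<b$ be integers.
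\begin{itemize}
\item[(i)] The event $O_f(T)$ that an open path in $\sfT_f$ joins $\ell_0$ to $\ell_{Tn}$ has probability at least $\rho^{3T}$.
\item[(ii)] There is an event $N_f(a,b)$ of probability at least $\rho^{12(b-a)}$, determined by the edges of $\sfT_f$ between heights $an$ and $(b+1)n$, on which the following holds. No open path with $2n$ edges starts from a vertex $z$ with height in $[an,bn]$ and $|d_f(z)|\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $i_k:=\lfloor f(2k)\rfloor$, so that $|i_{k+1}-i_k|\le1$. For $0\le k<T$, ask for a vertical crossing $\gamma_k$ of $[i_k,i_k+1;2k,2k+3]$, and for crossings of $[i_k-1,i_k+2;2k+2,2k+3]$ in both horizontal directions. These bricks lie in $\sfT_f$. By FKG, all the crossings exist with probability at least $\rho^{3T}$. By (G), we can then pass from $\gamma_k$ to $\gamma_{k+1}$ between heights $(2k+2)n$ and $(2k+3)n$. These ranges of heights are disjoint, so the pieces form the required path.

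(ii) Consider a cell $Q=[i,i+1;j,j+1]$ and the following three decreasing events:
\begin{itemize}
\item $[i+1,i+2;j,j+2]$ has no left-right crossing;
\item $[i-1,i;j,j+2]$ has no right-left crossing;
\item $[i-1,i+2;j+1,j+2]$ has no vertical crossing.
\end{itemize}
Each has probability at least $\rho$. If all three occur, an open path starting in $Q$ cannot reach height $(j+2)n$, and so it has fewer than $2n$ edges.

Let $a\le j<b$. A vertex $(x,t)$ with $jn\le t\le(j+1)n$ and $|d_f(x,t)|\le1$ satisfies $|x/W-f(j)|\le3/2$. These vertices are covered by four cells on which $|x/W-f(j)|\le5/2$. On the boxes associated with these cells, $|d_f|\le7/2+1\le5$. Let $N_f(a,b)$ be the intersection of the three events over all $4(b-a)$ cells, and apply FKG.
\end{proof}

\subsection{Bounds on $D_n$}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
We may assume $n\ge2$. Let $s:=1-1/n$. The sequence $(D_m)$ is non-negative and non-increasing, so \eqref{eq:moment} gives
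\begin{equation}\label{eq:D}
\frac{Y(s)}{X(s)^2}\ge s(1-s^n)D_n\ge\frac{D_n}4.
\end{equation}
By Lemma~\ref{lem:reg}, we have $\chi_m\ge c\,w_n\theta_n^2$ for $n\le m\le2n$. Hence
\begin{equation}\label{eq:X}
X(s)\ge c\,n\,w_n\theta_n^2.
\end{equation}
The same lemma gives $\sigma_m\le Cw_n^2\chi_m$ for $m\le n$, and $\sigma_m\le C(m/n)^3w_n^3\theta_n^2$ for $m>n$. Therefore
\[
Y(s)\le Cw_n^2X(s)+Cw_n^3\theta_n^2\sum_{m>n}(m/n)^3e^{-m/n}\le Cw_n^2X(s),
\]
where the last step uses \eqref{eq:X}. By \eqref{eq:D} we get $D_n\le Cw_n^2/X(s)$, and \eqref{eq:X} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We surround a long slanted obstacle by two open paths, find a face between them, and then count faces.

\medskip\noindent\textbf{Step 1: the obstacle and the two paths.} Define
\[
g(r):=\frac r4,\qquad h(r):=\min\Big\{11,\ \frac{r-21}4,\ \frac{279-r}4\Big\}.
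\]
The functions $g$ and $g\pm h$ are $\frac12$-Lipschitz. We have $h=11$ on $[65,235]$, $h(1)=h(299)=-5$, and $|h|\le11$ on $[0,300]$. Let
\[
E:=O_{g-h}(300)\cap O_{g+h}(300)\cap N_g(65,234).
\]
Between heights $65n$ and $235n$, the sets $\sfT_{g\pm h}$ are disjoint from $\sfT_g$. So the third event is independent of the intersection of the first two, which are increasing. Lemma~\ref{lem:tube} and FKG give $\bbP(E)\ge c$.

Assume that $E$ occurs, and let $\lambda^\pm$ be a path realizing $O_{g\pm h}(300)$. Along $\lambda^\pm$ we have $|d_g(x,t)\mp h(t/n)|\le5$. Consequently:
\begin{itemize}
\item $|d_g|\le16$ along both paths;
\item at heights in $J:=[65n,234n]$, we have $d_g\le-6$ on $\lambda^-$ and $d_g\ge6$ on $\lambda^+$;
\item $\lambda^+\le\lambda^-$ at heights $n$ and $299n$.
\end{itemize}
By (P), the two paths meet at some height in $[n,65n)$ and at some height in $(234n,299n]$.

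\medskip\noindent\textbf{Step 2: finding a face.} Let $\mathcal P$ be the set of open paths $\gamma$ from $\ell_0$ to $\ell_{300n}$ such that
\[
\min\{\lambda^-,\lambda^+\}\le\gamma\le\max\{\lambda^-,\lambda^+\}.
\]
All of them go through the meeting points of $\lambda^-$ and $\lambda^+$, and satisfy $|d_g|\le16$. Because $N_g(65,234)$ occurs, they avoid $\{|d_g|\le1\}$ at heights in $J$. One step changes $d_g$ by less than $2$. So each $\gamma\in\mathcal P$ is either a \emph{left path}, with $d_g<-1$ throughout $J$, or a \emph{right path}, with $d_g>1$ throughout $J$.

Among the pairs $\gamma^-\le\gamma^+$ formed by a left path and a right path, choose one minimizing $\sum_t(\gamma^+(t)-\gamma^-(t))$. Such pairs exist, since the minimum and the maximum of $\lambda^\pm$ form one. No third path of $\mathcal P$ lies between $\gamma^-$ and $\gamma^+$, because it could replace one of them and reduce the sum.

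Let $u$ be the last common vertex of $\gamma^-$ and $\gamma^+$ below $J$, and $v$ the first one above $J$. Their heights satisfy
\begin{equation}\label{eq:heights}
n\le t_u<65n,\qquad234n<t_v\le299n.
\end{equation}
Strictly between these heights we have $\gamma^-<\gamma^+$. So the two paths use both edges leaving $u$ and both edges entering $v$, and $v\in I_u$.

We claim that $(u,v)$ is a face. If not, the vertex preceding $v$ on one of the two paths belongs to $I_u$. There is then an open path $\pi$ from $u$ to $v$ which shares its first edge with one of $\gamma^\pm$ and its last edge with the other. Extend $\pi$ along $\gamma^-$ below $u$ and above $v$. The path
\[
\max\big\{\gamma^-,\min\{\pi,\gamma^+\}\big\}
\]
belongs to $\mathcal P$ and lies between $\gamma^-$ and $\gamma^+$. It differs from one of them at height $t_u+1$ and from the other at height $t_v-1$. This contradiction proves the claim.

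Write $v-u=(x,t)$. By \eqref{eq:heights}, we have $169n<t\le300n$. Since $|d_g|\le16$ at $u$ and at $v$,
\[
x\ge\Big(\frac{169}4-32\Big)W\ge W.
\]
Finally, \eqref{eq:heights} and the path $\gamma^-$ show that $\ell_{t_u-n}\to u$ and $v\to\ell_{t_v+n}$.

\medskip\noindent\textbf{Step 3: counting.} For fixed $u$ and $v$, the three events
\[
\{\ell_{t_u-n}\to u\},\qquad\{(u,v)\text{ is a face}\},\qquad\{v\to\ell_{t_v+n}\}
\]
involve disjoint sets of edges. Their probabilities are $\theta_n$, $\Pi(v-u)$ and $\theta_n$. At most $CnW$ vertices $u$ satisfy $n\le t_u<65n$ and $|d_g(u)|\le16$. A union bound gives
\[
c\le\bbP(E)\le CnW\theta_n^2\sum_{n<t\le300n}\ \sum_{x\ge W}\Pi(x,t)\le\frac{Cn\theta_n^2}{W}\,(D_n-D_{300n}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:crit}]
The upper bound by $w_n/(n\theta_n^2)$ is Proposition~\ref{prop:upper}. Since $D_{300n}\ge0$, Proposition~\ref{prop:lower} gives the matching lower bound for even $n\ge n_0$. It extends to all $n$ by \eqref{eq:reg} and the monotonicity of $(D_n)$ and $(\theta_n)$.

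For even $n\ge n_0$, the two propositions together give $D_n-D_{300n}\ge cD_n$, that is,
\[
D_{300n}\le(1-c)D_n.
\]
Iterating along $n=300^kn_0$ and using monotonicity, we obtain $D_n\le Cn^{-\kappa}$ for some $\kappa\in(0,1]$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

\subsection{Relation between $D_\infty$ and the edge speed}

We now complete the proof of Theorem~\ref{thm:sum}.

\begin{proof}[Proof of \eqref{eq:super}]
Fix $p>p_c$, and write $\alpha=\alpha(p)$ and $\theta=\theta(p)$. Let $L_n$ be the smallest $x$ such that $(y,0)\to(x,n)$ for some $y\ge0$. It has the law of $-R_n$.

Suppose that $0\to\ell_n$, that $\ell_0\to(x,n)$, and that $L_n\le x\le R_n$. By (P), there are open paths from $0$ to $(L_n,n)$ and to $(R_n,n)$. By (P) again, an open path from $\ell_0$ to $(x,n)$ meets one of them, so $0\to(x,n)$. The FKG inequality gives
\[
\tau_p(x,n)\ge\theta^2\,\bbP_p(R_n\ge x)\,\bbP_p(R_n\ge-x).
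\]
In the other direction we have \eqref{eq:twoarms} and $\tau_p(x,n)\le\bbP_p(R_n\ge|x|)$. By (D), whenever $(x_n,n)\in\bbL$ and $x_n/n\to y$,
\[
\lim_{n\to\infty}\tau_p(x_n,n)=\begin{cases}\theta^2&\text{if }|y|<\alpha,\\0&\text{if }|y|>\alpha.\end{cases}
\]
The vertices of $\ell_n$ have spacing $2$, and $\tau_p(x,n)=0$ for $|x|>n$. Dominated convergence therefore yields
\[
\frac{\chi_n(p)}n\longrightarrow\frac{\theta^2}2\int_{-\alpha}^\alpha dy=\alpha\theta^2,\qquad
\frac{\sigma_n(p)}{n^3}\longrightarrow\frac{\theta^2}2\int_{-\alpha}^\alpha y^2\,dy=\frac{\alpha^3\theta^2}3.
\]
It follows that, as $s\uparrow1$,
\[
X_p(s)\sim\frac{\alpha\theta^2}{(1-s)^2}\qquad\text{and}\qquad Y_p(s)\sim\frac{2\alpha^3\theta^2}{(1-s)^4}.
\]
Proposition~\ref{prop:moment} now gives $D_\infty(p)=2\alpha/\theta^2$.
\end{proof}

\subsection{A diffusive lower bound on $w_n$}

The following bound is weaker than the result of Spece \cite{Spe26}, but it is all we need. Its proof is the simplest case of the projection argument used there, and rests on Durrett's lemma on adding one site to an initial set \cite[Section~3]{Dur84}.

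\begin{proposition}\label{prop:diff}
For all $n\ge1$, we have $w_n\ge c\sqrt n$.
\end{proposition}

\begin{proof}
For $0\le k<n$, let $\eta_k$ be the indicator that the edge from $(R_k,k)$ to $(R_k+1,k+1)$ is open. The position of this edge is determined by the edges below height $k$. So the $\eta_k$ are independent Bernoulli variables of parameter $p_c$.

Fix $k$, condition on all the other edges below height $k+1$, and put $y:=R_k+1$. When $\eta_k=0$, the sites reached at height $k+1$ from the half-line form a set $S\subset(-\infty,y-2]$. When $\eta_k=1$, they form $S\cup\{y\}$. Let $r(A)$ be the right-most site at height $n$ reached from $A\times\{k+1\}$, with $r(A)=-\infty$ if there is none. Then
\begin{align*}
r(S\cup\{y\})-r(S)&=\big(r(\{y\})-r(S)\big)^+\\
&\ge\big(r(\{y\})-r((-\infty,y-2])\big)^+\\
&=r((-\infty,y])-r((-\infty,y-2]).
\end{align*}
By translation invariance, the last difference has mean $2$. Hence $\Cov(R_n,\eta_k)\ge2p_c(1-p_c)$, and Bessel's inequality gives
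\[
\Var(R_n)\ge\sum_{k<n}\frac{\Cov(R_n,\eta_k)^2}{p_c(1-p_c)}\ge4p_c(1-p_c)\,n.
\]
The claim follows from (B).
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:1}, \ref{thm:2} and \ref{thm:3}}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
By (B) and \eqref{eq:crit},
\begin{equation}\label{eq:final}
\bbE(R_n\mid0\to\ell_n)\le Cw_n\le Cn\theta_n^2D_n\le Cn^{1-\kappa}\theta_n^2,
\end{equation}
which is the statement with $\ep=\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
By \eqref{eq:final} and Proposition~\ref{prop:diff},
\[
\theta_n^2\ge c\,n^{\kappa-1}w_n\ge c\,n^{\kappa-1/2}.
\]
Take square roots and choose $\ep$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Let $p>p_c$. Since $D_\infty(p)\le2p$, the identity \eqref{eq:super} gives $\alpha(p)\le p\,\theta(p)^2$.

For the second statement, we compare $D_n(p)$ with $D_n(p_c)$. Let $1\le t\le n$. The event defining $\Pi_p(x,t)$ depends on at most $t(t+1)\le2n^2$ edges. The standard monotone coupling therefore gives
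\[
|\Pi_p(x,t)-\Pi_{p_c}(x,t)|\le2n^2(p-p_c).
\]
At most $2n^2$ vertices satisfy $1\le t\le n$ and $|x|\le t$, and $x^2\le n^2$ for each of them. By \eqref{eq:crit},
\[
D_\infty(p)\le D_n(p)\le Cn^{-\kappa}+4n^6(p-p_c).
\]
Choose $n=\lceil(p-p_c)^{-1/7}\rceil$. As $\kappa\le1$, we obtain $D_\infty(p)\le C(p-p_c)^{\kappa/7}$. Finally, \eqref{eq:super} and (D) give
\[
\theta(p)^2=\frac{2\alpha(p)}{D_\infty(p)}\ge c\,(p-p_c)^{1-\kappa/7}.\qedhere
\]
\end{proof}

\end{document}
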